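\documentclass[a4paper,10pt,reqno]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[center]{titlesec}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tg}{\tilde g}
\newcommand{\Ro}{\mathring{\mathrm R}}

\title{\LARGE\textbf{Poincaré-Einstein metrics on $\RR^4$ forming cusps\\ with controlled conformal infinity}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
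\maketitle

\begin{abstract}
We construct smooth curves of Poincaré-Einstein metrics on $\RR^4$ which form any prescribed number of hyperbolic cusps while their conformal infinity moves periodically among smooth conformal classes on $\mathbb S^3$. Hence the boundary map of the $4$-ball is not proper, even on one path component of the moduli space, and some conformal class on $\mathbb S^3$ has infinitely many fillings on the ball. This disproves a conjecture of Anderson in the setting of controlled conformal infinity. The main tool is a way of attaching $2$-handles to Poincaré-Einstein manifolds. It also shows that every $4$-dimensional $2$-handlebody carries such curves.
\end{abstract}

\section*{Introduction}

A \textit{Poincaré-Einstein metric} on a compact $4$-manifold $X$ with boundary is a metric $g$ on its interior such that
\begin{equation}
\Ric(g)=-3g
\end{equation}
and such that $x^2g$ extends to a metric on $X$, where $x$ is a defining function of $\partial X$. The conformal class induced on $\partial X$ is the \textit{conformal infinity}. One wants to know which conformal classes arise, and how many times. On the ball, a class close to the round one has a filling \cite{GL}, and this filling is unique \cite{CGQ}.

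Anderson's global approach \cite{And05,And08} studies the \textit{boundary map} $\Pi$, which sends a metric to its conformal infinity. It is defined on the moduli space $\mathcal E(X)$ of Poincaré-Einstein metrics modulo diffeomorphisms fixing $\partial X$. A degree can be attached to a component of $\mathcal E(X)$ if $\Pi$ is proper on it. One must therefore understand how metrics degenerate \emph{while their conformal infinity stays in a compact set}. One possibility is the formation of \textit{cusps}, that is, of ends of finite volume in the limit. Anderson raised two questions about it.

\begin{quest}[\cite{And05}]\label{q1}
Can cusps form inside a single component of $\mathcal E(X)$?
\end{quest}

\begin{quest}[\cite{And05}]\label{q2}
Does the topology of $X$ restrict cusp formation? Is it impossible on the $4$-ball?
\end{quest}

He tentatively conjectured that it is impossible on the ball. We show that it does occur there, inside one component and with controlled conformal infinity.

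\subsection*{Earlier examples of cusp formation}

The examples known to us are of two kinds. In the first kind, the conformal infinity is fixed and the metrics are obtained by Dehn filling a cusp along longer and longer curves. Anderson's toral black holes live on $\RR^2\times T^2$ and lie in distinct components of the moduli space \cite{And03,And05}. Craig's examples \cite{Cra} have infinitely many topologies. Li and Liu \cite{LL} recently obtained non-hyperbolic limits by filling cusped metrics on $(0,\infty)\times T^3$. None of these constructions takes place on the ball.

The second kind is due to Alvarado, Ozuch and Santiago \cite{AOS}. They found a two-parameter family of explicit metrics on $\RR^4$, with bounded renormalized volume, forming one or two cusps. This answers both questions when no control is required at infinity. However, their cusps run out to the conformal infinity, which degenerates as well, so these examples do not test the properness of $\Pi$. For Kähler-Einstein metrics, which have different asymptotics, continuous cusp formation is described in \cite{FHJ,LLV}.

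\subsection*{Families forming cusps behind a smooth conformal infinity}

\subsubsection*{Degeneration on $\RR^4$}

We identify $\RR^4$ with the interior of the ball $B^4$. Below, $\Lambda\subset\RR^2$ is the cusp lattice of the figure-eight knot.

\begin{thm}[Section \ref{sec:deg}]\label{thm:ball}
Let $k\geqslant1$ and $\eta>0$. For $A$ large, there is a smooth family $(g_v)$ of Poincaré-Einstein metrics on $\RR^4$, parametrized by $\Omega=\{v\in(\RR^2)^k:\min_i|v_i|>A\}$, with the following properties.
\begin{enumerate}
\item Up to diffeomorphism, the conformal infinity of $g_v$ depends only on the class of $v$ in the compact torus $(\RR^2/\Lambda)^k$. For $\lambda\in(\Lambda\setminus\{0\})^k$, the curve $t\mapsto g_{t\lambda}$, pulled back by a suitable smooth path of diffeomorphisms of $B^4$, has a conformal infinity which is $1$-periodic in $t$.
\item Every sequence with $\min_i|v_i|\to\infty$ has a subsequence along which $g_v$ converges to a complete Einstein metric on the complement of $k$ disjoint $2$-tori in $\RR^4$. The limit is Poincaré-Einstein at the boundary of the ball, and along each torus it has a cusp
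$$dr^2+e^{-2r}g_{T^3}+\mathcal O(e^{-r/2}),\qquad r\to+\infty,$$
with $g_{T^3}$ flat. Up to diffeomorphisms, the convergence is smooth on compact sets, and the compactified metrics converge in $C^2$ up to the conformal boundary.
\item The renormalized volume is uniformly bounded, and all sectional curvatures lie in $[-\frac32-\eta,\eta]$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:proper}
There is a smooth conformal class on $\mathbb S^3$ which is the conformal infinity of infinitely many pairwise non-isometric Poincaré-Einstein metrics on $B^4$, all in one path component of $\mathcal E(B^4)$. The map $\Pi$ is not proper on this component.
\end{cor}

The upper bound $\eta$ cannot be replaced by $0$, since a complete nonpositively curved metric on $\RR^4$ has infinite injectivity radius. The following refinement of Question \ref{q2} is not settled here.

\begin{quest}
Can cusps form with controlled conformal infinity in the component of the hyperbolic metric?
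\end{quest}

\begin{rem}
We do not know in which component our metrics lie. Along our curves the conformal infinity is periodic, so it converges along sequences but not as $t\to\infty$. Our cusps do not disconnect the manifold, so the question of \cite{AOS} on splitting off a piece of finite volume also remains open.
\end{rem}

\subsubsection*{Degeneration on other topologies}

Let $L=\Delta_L+6$, where $\Delta_L$ is the Lichnerowicz Laplacian on symmetric $2$-tensors. A Poincaré-Einstein metric is \textit{nondegenerate} if $L$ has no $L^2$ kernel. Hyperbolic metrics are nondegenerate.

\begin{thm}[Section \ref{sec:deg}]\label{thm:handles}
If $X$ carries a nondegenerate Poincaré-Einstein metric, then so does every manifold obtained from $X$ by attaching $1$-handles and $2$-handles, along any knots and with any framings.
\end{thm}

The case of $1$-handles is the boundary connected sum of Mazzeo and Pacard \cite{MP}. To our knowledge the case of $2$-handles is new.

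\begin{thm}[Section \ref{sec:deg}]\label{thm:all}
Let $X$ be a compact connected $4$-manifold which either is built from handles of index at most $2$ or, more generally, carries a nondegenerate Poincaré-Einstein metric. Then Theorem \ref{thm:ball} and Corollary \ref{cor:proper} hold with $X$ in place of $B^4$, except that the sectional curvature is only claimed to be uniformly bounded.
\end{thm}

Every closed orientable connected $3$-manifold bounds such a handlebody \cite{Lic}. So each of them has a conformal class with infinitely many fillings on a fixed $4$-manifold.

\subsection*{Outline of the construction}

We start from the product of a knot complement with a line and close it up into a hyperbolic manifold $N_v$ with a cusp of rank $3$. The closing involves a twist $v\in\RR^2$. The manifold only depends on $v$ modulo $\Lambda$, but $v$ itself selects a curve in the cusp whose length tends to infinity with $|v|$. Filling along this curve and attaching one $2$-handle always produces $B^4$. The metric on the handle is a black hole whose mass varies slowly along the horizon.

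The filling of cusps is that of Anderson \cite{And06}, and our norm on the cusps is adapted from Bamler \cite{Bam}. Degeneration by twisting goes back to Kerckhoff and Thurston \cite{KT} in dimension $3$, and Anderson observed in \cite{And08} that his toral black holes are joined by curves once all diffeomorphisms are divided out. Black holes over hyperbolic surfaces were used for gluing by Fine and Premoselli \cite{FP}. Slowly varying black holes are familiar in physics \cite{BHMR}.

\paragraph{Conventions.} We require $x^2g$ to be of class $C^{2,1/2}$ on $X$, with smooth conformal infinity, and we use the corresponding topology on metrics. By \cite[Theorem A]{CDLS}, such an Einstein metric on a $4$-manifold is smoothly conformally compact after a change of collar coordinates. We set $s=7/4$ throughout. The operator $\Ro$ is the action of the curvature on symmetric $2$-tensors, with $\Ro g=\Ric$. Thus $L=\nabla^*\nabla-2\Ro$ when $\Ric=-3g$.

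\section{The model metrics}

\subsection{Black holes over a surface}\label{sec:bh}

For $\kappa\in[-1,\frac14]$, set
$$a=\tfrac13\big(1+\sqrt{1-3\kappa}\big)\in[\tfrac12,1],\qquad m=a^2(1-a)\geqslant0,\qquad V(r)=r^2+\kappa-\frac{2m}{r}.$$
Then $\kappa=2a-3a^2$, $V(a)=0$ and $V'(a)=2$. Let $D=\RR^2$ have polar coordinates $(q,\theta)$, and let $(\Sigma,\gamma)$ be a surface. On $D\times\Sigma$, with $r=\sqrt{q^2+a^2}$, consider
\begin{equation}\label{eq:bh}
G_\kappa=\frac{dr^2}{V}+Vd\theta^2+r^2\gamma=\frac{dq^2}{Er^2}+Eq^2d\theta^2+r^2\gamma,\qquad E=1+\frac{2a(1-a)}{r(r+a)}.
\end{equation}
The last expression is smooth at $q=0$, where $E=1/a$, and it depends smoothly on $\kappa$. It is conformally compact with defining function $\rho=(1+q^2)^{-1/2}$ and conformal infinity $d\theta^2+\gamma$. The derivatives of $G_\kappa$ in $\kappa$ are $\mathcal O(\rho^2)$, together with their covariant derivatives.

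If $\gamma$ has Gauss curvature $K$, the warped product formulas give
\begin{equation}\label{eq:ricbh}
\Ric(G_\kappa)+3G_\kappa=(K-\kappa)\gamma .
\end{equation}
Suppose $K\equiv\kappa$ and put $\mu=m/r^3$. The curvature operator is diagonal in an orthonormal frame adapted to the product. The planes tangent to $D$ and to $\Sigma$ have curvature $-1+2\mu$, and the mixed planes have curvature $-1-\mu$. Since $0\leqslant2\mu\leqslant1+\kappa/a^2$, the sectional curvatures lie in $[-\frac32,0]$ for $\kappa\leqslant0$.

For $\kappa=-1$ the metric is hyperbolic. More precisely, let $(x,u,\xi)\in(0,\infty)\times\RR\times\RR^2$ and $R=\sqrt{x^2+|\xi|^2}$. With $q=|\xi|/x$ and $\theta=\arg\xi$, we have $\rho=x/R$ and
\begin{equation}\label{eq:hyp}
\frac{dx^2+du^2+|d\xi|^2}{x^2}=G_{-1}\quad\text{for}\quad\gamma=\frac{dR^2+du^2}{R^2}.
\end{equation}

\subsection{A hyperbolic manifold with a twisted cusp}

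Let $M$ be the complement of the figure-eight knot with its complete hyperbolic metric. Write an embedded cusp of $M$ as $\{x\geqslant1\}\times T^2$, with $T^2=\RR^2/\Lambda$ and metric $x^{-2}(dx^2+|dz|^2)$. Let $M_0$ be the compact remainder. The metric $dt^2+\cosh^2(t)\,g_M$ on $M\times\RR$ is hyperbolic. In the half-space model of $\HH^4$, the part lying over the cusp of $M$ is $\{x>0,\ x^2+y^2\geqslant1\}\times T^2$, with metric
$$g_c=x^{-2}(dx^2+e),\qquad e=dy^2+|dz|^2 .$$

For $v\in\RR^2$, remove $\{|y|>2\}$ from this part and identify $(x,-2,z)$ with $(x,2,z+v)$. We obtain a complete hyperbolic manifold
$$N_v=(M_0\times\RR)\cup\big\{(x,y,z)\in(0,\infty)\times T^3_v:\ |y|\leqslant2,\ x^2+y^2\geqslant1\big\},$$
where
$$T^3_v=\RR^3/(\Lambda+\ZZ\sigma_v),\qquad\sigma_v=(4,v).$$
It has one cusp $\{x\geqslant2\}\times T^3_v$ and is otherwise conformally compact. It depends only on $v$ modulo $\Lambda$. In particular, the flat tori $(T^3_v,e)$ have bounded diameter and volume.

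Let $\mathcal K\subset\{x=0,\ y=\frac32\}$ be a closed geodesic of $T^2$ which is a meridian of the knot. We give it the framing defined by parallel translation.

\subsection{Filling the cusp}

Let $x_v=3|\sigma_v|/4\pi$, and let $\vartheta$ be the constant unit $1$-form dual to the direction of $\sigma_v$. On $\{x\leqslant x_v\}\times T^3_v$, collapse the circles parallel to $\sigma_v$ at $x=x_v$, and consider
\begin{equation}\label{eq:fill}
x^{-2}\Big(\frac{dx^2}{F}+e-(1-F)\vartheta^2\Big),\qquad F=1-(x/x_v)^3 .
\end{equation}
The substitution $r=2x_v/3x$, $\vartheta=\frac23x_v\,d\theta$ turns \eqref{eq:fill} into $G_0$ with $\gamma$ flat, and $\theta$ increases by $2\pi$ along $\sigma_v$. So \eqref{eq:fill} is a smooth Einstein metric, with universal cover $(D\times\RR^2,G_0)$. The set $\{x=x_v\}$ is a $2$-torus, which we call the \textit{core}. On $\{x\leqslant x_v/2\}$, the metric \eqref{eq:fill} differs from $g_c$ by $\mathcal O((x/x_v)^3)$, with all derivatives.

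Let $\overline N_v$ be the compact manifold obtained from $N_v$ by adding its conformal boundary and filling its cusp in this way. As a smooth manifold it makes sense for every $v\in\RR^2$: for small $|v|$, replace $x_v$ by any smooth function larger than $3$.

\begin{lem}\label{lem:ball}
For every $v$, attaching a $2$-handle to $\overline N_v$ along $\mathcal K$ gives $B^4$.
\end{lem}

\begin{proof}
The resulting manifolds form a smooth bundle with compact fibers over $\RR^2$, so we may take $v=0$. Then $T^3_0=(\RR/4\ZZ)\times T^2$ and $\overline N_0=(M_0\times I)\cup(\Delta\times T^2)$. Here $I$ is the compactified line, and $\Delta$ is the surface $\{0\leqslant x\leqslant x_0,\ x^2+y^2\geqslant1\}$, $y\in\RR/4\ZZ$, with the circle $x=x_0$ collapsed to a point.

The surface $\Delta$ is a disc. Its boundary consists of the half circle, along which $\Delta\times T^2$ is glued to $\partial M_0\times I$, and of a segment in $\{x=0\}$. Hence $\Delta\times T^2$ is a collar, and $\overline N_0\cong M_0\times I$ after rounding corners. Under this identification $\mathcal K$ is a meridian of $\partial M_0\times\{pt\}$, framed by this torus. The $2$-handle is therefore the product of $I$ with a $3$-dimensional $2$-handle attached to $M_0$ along a meridian. The latter turns $M_0$ into a $3$-ball, so we get $B^3\times I$.
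\end{proof}

\section{Approximate Einstein metrics}\label{sec:approx}

Let $Y$ be a compact manifold with a nondegenerate, smoothly compactified Poincaré-Einstein metric. Let $k\geqslant0$, and let $v\in(\RR^2)^k$ satisfy $\min_i|v_i|>A$. We call $Y\sqcup N_{v_1}\sqcup\dots\sqcup N_{v_k}$ the \textit{base}. All cusps are treated alike, and we write $x_v$ for $x_{v_i}$ in the $i$-th one.

Fix finitely many disjoint \textit{attaching spheres} in the conformal boundary of the base. Each is a pair of points or a framed knot. Those in $N_{v_i}$ lie in $\{1<|y|<2\}$ and do not depend on $v$. Extend the coordinate $x$ to a defining function on the whole base, smaller than $2$ outside the cusps, such that near the attaching spheres the metric is
$$x^{-2}(dx^2+b_x),\qquad b_x=b_0+\mathcal O(x^2).$$
On $Y$ this is the usual geodesic normal form.

Near an attaching point, take normal coordinates $\xi\in\RR^3$ for $b_0$ and set $b^\flat=|d\xi|^2$. Near a knot of length $\ell$, take Fermi coordinates $(u,\xi)\in\RR/\ell\ZZ\times\RR^2$ given by the framing and set $b^\flat=du^2+|d\xi|^2$. In both cases, with $R=\sqrt{x^2+|\xi|^2}$, we have $b_x-b^\flat=\mathcal O(R)$. Fix a small $R_0$ and put $\rho=x/\hat R$, where $\hat R$ is positive and smooth off the attaching spheres, equals $R$ on $\{R\leqslant R_0\}$, and equals $1$ outside $\{R\leqslant2R_0\}$.

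\subsection{The gluing}

Let $\chi$ be a cutoff function with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$, and let $\eps>0$ be small. Near each attaching sphere, we replace $b_x$ by $b^\flat+\chi(R/\eps)(b_x-b^\flat)$. The metric is then hyperbolic on $\{R\leqslant\eps\}$. We remove $\{R<\eps/2\}$ and proceed as follows.

\paragraph{$1$-handles.} For a pair of points, we identify the two hemispheres $\{R=\eps/2\}$ by an orthogonal map in $\xi$. The inversion in such a hemisphere is an isometry preserving $\rho$, so the metric and $\rho$ are smooth.

\paragraph{$2$-handles.} Near a knot, set $\tau=\log(\eps/2R)$. By \eqref{eq:hyp}, the metric on $\{\eps/2\leqslant R\leqslant\eps\}$ is $G_{-1}$, with $\gamma=d\tau^2+f^2du^2$ and $f=2e^\tau/\eps$. We extend $\gamma$ over a disc $\Sigma$ glued along $\{\tau=0\}$.

Fix a smooth nonincreasing function $P$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Extend $f$ to $\tau\geqslant0$ by $f'/f=P(\eps\tau)$. The Gauss curvature is
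$$K=-P(\eps\tau)^2-\eps P'(\eps\tau).$$
For $\tau\geqslant1/\eps$, the surface is a flat cylinder of circumference at least $2\ell/\eps$. We close it with a fixed smooth convex cap, rescaled to this circumference. On all of $\Sigma$ we then have
\begin{equation}\label{eq:slow}
-1\leqslant K\leqslant C\eps,\qquad|\nabla^jK|_\gamma\leqslant C_j\eps\quad(j\geqslant1),
\end{equation}
and the injectivity radius at points of $\Sigma$ tends to infinity as $\eps\to0$.

We glue $D\times\Sigma$ along $D\times\partial\Sigma=\{R=\eps/2\}$. After compactification, this is the attachment of a $2$-handle with the given framing. On it we use the last expression in \eqref{eq:bh}, where $\kappa$ is now the \emph{function} $K$ on $\Sigma$, and we set $\rho=(1+q^2)^{-1/2}$.

\paragraph{Cusps.} We fill each cusp with \eqref{eq:fill}, where $F$ is replaced by $1-\chi(x-1)(x/x_v)^3$.

\medskip
We obtain a compact manifold $X_v$ with a smoothly conformally compact metric $\tg=\tg_{\eps,v}$ and a defining function $\rho$. Outside the filled cusps $\{x\geqslant2\}$, these data depend only on $v$ modulo $\Lambda^k$. Define a weight by
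\begin{equation}
w=\rho^s\ \text{ outside the cusps},\qquad w=x^{-1/2}+(x/x_v)^s\ \text{ on }\{x\geqslant3\},
\end{equation}
and interpolate on $\{2\leqslant x\leqslant3\}$. It is uniformly bounded above.

\subsection{Estimates}

In the rest of this section and in Section \ref{sec:pert}, $\eps$ is small, $A$ is large, and constants do not depend on $\eps$ or $v$.

\begin{lem}\label{lem:approx}
The metrics $\tg$ have the following properties.
\begin{enumerate}
\item The curvature, $d\log w$, and all their derivatives are bounded.
\item The tensor $\Ric(\tg)+3\tg$ and its derivatives are $\mathcal O(\eps\rho^2)$ outside the cusps. In the cusps they are $\mathcal O(A^{-3})$ and supported in $\{2\leqslant x\leqslant3\}$.
\item As $\rho\to0$, the curvature is that of hyperbolic space up to $\mathcal O(\rho)$, and $\nabla^*\nabla\rho^c=\big(c(3-c)+\mathcal O(\rho)\big)\rho^c$ for each fixed $c$.
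\item Let $\eps_j\to0$, and let $p_j$ be points with $\rho(p_j)$ bounded below, which lie in a $2$-handle or satisfy $R(p_j)\to0$. Along a subsequence, the manifolds pointed at $p_j$ converge smoothly to one of the following:
\begin{itemize}
\item $G_\kappa$ with $\kappa\in[-1,0]$, over the complete simply connected surface of curvature $\kappa$, and $\rho\to(1+q^2)^{-1/2}$;
\item $\HH^4$, and $\rho\to1/\cosh d$, where $d$ is the distance to a geodesic.
\end{itemize}
\end{enumerate}
\end{lem}

\begin{proof}
Outside the cusps, the metric $\rho^2\tg$ has uniformly bounded geometry up to the boundary, the derivatives of $\rho$ are bounded for it, and $d\rho$ has length $1$ along the boundary. Near an attaching sphere this is seen by rescaling the coordinates by $R$. In a $2$-handle it follows from \eqref{eq:bh} and \eqref{eq:slow}. The formulas for a conformal change now give 3, and also 1 outside the cusps. In the cusps, 1 and 2 follow from \eqref{eq:fill}.

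We prove 2 on $\{\eps\leqslant R\leqslant2\eps\}$. Divide the coordinates by $\eps$, so that $x$ is comparable to $\rho$. Then $\tg=x^{-2}\bar g$ with $\bar g=dx^2+\bar b_x$, and $\bar b_x$ is within $\mathcal O(\eps)$ of the Euclidean metric in every $C^j$. Moreover $\partial_x\bar b_x=0$ at $x=0$, because $\partial_xR$ and $\partial_xb_x$ vanish there. Hence $\bar\nabla^2x=\frac12\partial_x\bar b_x=\mathcal O(\eps x)$. Since $|dx|_{\bar g}=1$,
$$\Ric(\tg)+3\tg=\Ric(\bar g)+x^{-1}\big(2\bar\nabla^2x+(\tr_{\bar g}\bar\nabla^2x)\,\bar g\big).$$
This is $\mathcal O(\eps)$ for $\bar g$, hence $\mathcal O(\eps\rho^2)$ for $\tg$, and likewise for its derivatives.

In a $2$-handle, fix a point above $p\in\Sigma$ and freeze $\kappa=K(p)$. On the unit ball around this point, \eqref{eq:slow} shows that $K-\kappa=\mathcal O(\eps)$. So $\tg-G_\kappa=\mathcal O(\eps\rho^2)$ with all derivatives. The right-hand side of \eqref{eq:ricbh} satisfies the same bound, as $|\gamma|=\mathcal O(\rho^2)$. Everywhere else outside the cusps, $\tg$ is Einstein. This proves 2.

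Finally, near an attaching sphere $\tg$ is within $\mathcal O(R)$ of the hyperbolic model. Statement 4 follows from this, from \eqref{eq:hyp} and \eqref{eq:slow}, and from the growth of the injectivity radius of $\Sigma$. The second limit arises at the $1$-handles.
\end{proof}

\section{Perturbation to Einstein metrics}\label{sec:pert}

\subsection{The equation and the norms}

For a small symmetric $2$-tensor $h$, set $g=\tg+h$. We use the Bianchi gauge, as in \cite{Biq}:
$$\Phi(h)=2\big(\Ric(g)+3g+\delta_g^*\beta(h)\big),\qquad\beta(h)=\delta_{\tg}h+\tfrac12d\tr_{\tg}h .$$
Then $D\Phi_0=L$, the operator $\Delta_L+6$ of $\tg$.

The cusps collapse, so we measure tensors in the tangent spaces. For a fixed small $\iota>0$, let
$$\|h\|_{j,w}=\sup_p\;w(p)^{-1}\,\|\exp_p^*h\|_{C^{j,1/2}(B(0,\iota))}.$$
By Lemma \ref{lem:approx}, we have $\|\Phi(0)\|_{0,w}\leqslant C(\eps+A^{-3})$, and the Schauder estimate holds uniformly:
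\begin{equation}\label{eq:schauder}
\|h\|_{2,w}\leqslant C\big(\sup|h|/w+\|Lh\|_{0,w}\big).
\end{equation}
For fixed $\eps$ and $v$, these norms define the usual spaces $\rho^sC^{j,1/2}$. We will use the following result of Lee \cite[Theorem C and Proposition D]{Lee}.
\begin{quote}
$(\ast)$ For an asymptotically hyperbolic metric of class $C^{2,1/2}$ in dimension $4$ and for $0<c<3$, the operator $L:\rho^cC^{2,1/2}\to\rho^cC^{0,1/2}$ is Fredholm of index $0$, and its kernel is the $L^2$ kernel.
\end{quote}

The flat metric on a cusp can be changed at no cost, and the norm has to allow for this. Let $U=(U_1,\dots,U_k)$ be constant symmetric $2$-tensors on $\RR^3$, trace-free for $e$. Let $\hat U$ equal $\zeta x^{-2}U_i$ on the $i$-th cusp and $0$ elsewhere. Here $\zeta$ is a cutoff with bounded derivatives, supported in $[3,x_v/2]$ and equal to $1$ on $[4,x_v/4]$. Following \cite{Bam}, set
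$$\|h\|_*=\inf_U\big(|U|+\|h-\hat U\|_{2,w}\big).$$
This is an equivalent norm on $\rho^sC^{2,1/2}$. It controls the unweighted $C^{2,1/2}$ norm uniformly.

\begin{lem}\label{lem:quad}
We have $\|L\hat U\|_{0,w}\leqslant C|U|$. There is $c_0>0$ such that, for $\|h\|_*\leqslant c_0$,
$$\|D^2\Phi_h(h',h'')\|_{0,w}\leqslant C\|h'\|_*\|h''\|_* .$$
\end{lem}

\begin{proof}
In the unweighted Hölder norms, the derivatives of $\Phi$ are uniformly bounded near $0$. Split each of $h,h',h''$ as a tensor $\hat U$ plus a tensor bounded in $\|\cdot\|_{2,w}$. Every term involving one of the latter is $\mathcal O(w)$. It remains to bound $L\hat U$ and $D^2\Phi_{\hat U}(\hat U',\hat U'')$.

On the part of the support where $\zeta$ is not locally $1$, the weight is bounded below, so there is nothing to prove. On the rest, replacing $\tg$ by $g_c$ changes these expressions by $\mathcal O((x/x_v)^3)=\mathcal O(w)$. With background $g_c$ they vanish. Indeed, $g_c+x^{-2}U=x^{-2}(dx^2+e+U)$ is hyperbolic, and $x^{-2}U$ is trace-free and divergence-free for $g_c$. So $\Phi(x^{-2}U)=0$ for all small $U$.
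\end{proof}

\subsection{The linear estimate}

\begin{prop}\label{prop:linear}
For $\eps$ small and $A$ large, $L:\rho^sC^{2,1/2}\to\rho^sC^{0,1/2}$ is invertible and $\|h\|_*\leqslant C\|Lh\|_{0,w}$.
\end{prop}

\begin{proof}
By $(\ast)$, it suffices to prove the estimate. If it fails, there are $\eps_j\to0$, parameters $v^j$ with $\min_i|v^j_i|\to\infty$, and tensors $h_j$ with $\|h_j\|_*=1$ and $\|Lh_j\|_{0,w}\to0$. Choose $U_j$ with $|U_j|+\|h_j-\hat U_j\|_{2,w}\leqslant2$. We pass to subsequences freely, and assume that $U_j\to U$ and that $v^j$ converges modulo $\Lambda^k$. The bases then converge smoothly.

\smallskip\noindent\textit{Step 1: the base.} On compact subsets of the limiting base, $h_j$ converges in $C^2$ to a solution of $Lh=0$. It satisfies $|h|\leqslant C\rho^s$ outside the cusps, and $h=x^{-2}U_i+\mathcal O(x^{-1/2})$ in the $i$-th cusp. By Lemma \ref{lem:remove}, $|h|\leqslant Cx^s$ near the whole conformal boundary. Since $s>3/2$ and the cusps have finite volume, $h\in L^2$. Hence $h=0$, on $Y$ by nondegeneracy and on the other components by Lemma \ref{lem:vanish}. As $|x^{-2}U_i|$ is constant along the cusp, $U=0$.

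By Lemma \ref{lem:quad}, we may now replace $h_j$ by $h_j-\hat U_j$. We then have
$$\|h_j\|_{2,w}\leqslant2,\qquad\|h_j\|_*\to1,\qquad\|Lh_j\|_{0,w}\to0,$$
and $h_j\to0$ in $C^2$ on compact subsets of the base.

\smallskip\noindent\textit{Step 2: the handles and the cores.} Fix $\rho_1>0$ small and $x_1\geqslant4$. Call $\{x_1<x<x_v/x_1\}$ the \textit{neck} of a cusp. We claim that $(|h_j|+|\nabla h_j|)/w\to0$ uniformly on the complement of the necks in $\{\rho\geqslant\rho_1\}$. Let $p_j$ be points of this set. Along a subsequence, there are three cases.

If $p_j$ stays in a compact subset of the base, Step 1 applies. If $p_j$ is as in statement 4 of Lemma \ref{lem:approx}, then $h_j$ converges to a solution of $Lh=0$ with $|h|\leqslant C\rho^s$ on one of the limits listed there. It vanishes by Lemma \ref{lem:vanish}.

In the last case, $p_j$ lies in a cusp and $x(p_j)\geqslant x_v/x_1$. The universal covers of the regions $\{x\geqslant3\}$ exhaust $(D\times\RR^2,G_0)$. After a translation of $\RR^2$, the lifts of $p_j$ stay in a compact set, and $w\to(2/3r)^s$ locally uniformly. So the lifts of $h_j$ converge to a solution of $Lh=0$ with $|h|\leqslant Cr^{-s}$, which vanishes by Lemma \ref{lem:vanish}. This proves the claim.

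\smallskip\noindent\textit{Step 3: near the conformal boundary.} By statement 3 of Lemma \ref{lem:approx}, we can choose $\rho_1$ independent of $j$ so that Lemma \ref{lem:max} applies on $\{\rho\leqslant\rho_1\}$ with $\psi=\rho^s+\delta\rho^{3/2}$, for every $\delta>0$. The ratio $|h_j|/\psi$ tends to $0$ at the conformal boundary. Considering its maximum and letting $\delta\to0$, we get
$$\sup_{\rho\leqslant\rho_1}|h_j|/w\leqslant\sup_{\rho=\rho_1}|h_j|/w+16\sup|Lh_j|/w\longrightarrow0 .$$

\smallskip\noindent\textit{Step 4: the necks.} The constants $C$ below do not depend on $x_1$, and $o(1)$ refers to $j\to\infty$ with $x_1$ fixed. On a neck, let $h^0_j$ be the average of $h_j$ under the translations of $T^3_v$. The cross-section at height $x$ has diameter $\mathcal O(1/x)$, so $|h_j-h_j^0|\leqslant Cw/x_1$. The operator $L_c$ of $g_c$ commutes with averaging, and the coefficients of $L-L_c$ are $\mathcal O(x_1^{-3})$. Therefore
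$$|L_ch_j^0|\leqslant\big(Cx_1^{-3}+o(1)\big)w .$$
By Step 2, $|h_j^0|+|\nabla h_j^0|=o(1)\,w$ at both ends of the neck. Lemma \ref{lem:ode} provides trace-free tensors $U'_j$, one for each cusp, with
$$|h_j-\hat U_j'|\leqslant\big(C/x_1+o(1)\big)w\quad\text{on the necks}.$$
The minimum of $w$ on each neck tends to $0$, and $|h_j|\leqslant Cw$. Hence $U_j'\to0$. On the support of $\hat U'_j$ outside the necks, $w$ is bounded below in terms of $x_1$. With Steps 2 and 3, the last inequality thus holds on all of $X_{v^j}$.

By \eqref{eq:schauder} and Lemma \ref{lem:quad}, we conclude that $\|h_j\|_*\leqslant C/x_1+o(1)$. For $x_1$ large, this contradicts $\|h_j\|_*\to1$.
\end{proof}

\subsection{The Einstein metrics}

\begin{prop}\label{prop:solve}
For $\eps$ small and $A$ large, $X_v$ carries a Poincaré-Einstein metric $g_v=\tg+h_v$ which has the conformal infinity of $\tg$, depends smoothly on $v$, and satisfies
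\begin{equation}\label{eq:small}
\|h_v\|_*\leqslant C(\eps+A^{-3}).
\end{equation}
If $k=0$, this metric is nondegenerate.
\end{prop}

\begin{proof}
By Lemma \ref{lem:quad} and Proposition \ref{prop:linear}, the map $h\mapsto h-L^{-1}\Phi(h)$ is a contraction of a $\|\cdot\|_*$-ball of fixed small radius. Its unique fixed point $h_v$ in this ball solves $\Phi(h_v)=0$ and satisfies \eqref{eq:small}. Moreover, $D\Phi_{h_v}$ is invertible. The equation is elliptic, so $h_v$ is smooth in the interior.

Apply the Bianchi operator of $g_v$ to $\Phi(h_v)=0$. The $1$-form $\omega=\beta(h_v)$ then satisfies $\nabla^*\nabla\omega=\Ric_{g_v}(\omega)$. It tends to $0$ at infinity, and $\Ric_{g_v}<0$ by \eqref{eq:small}. The maximum principle gives $\omega=0$, so $g_v$ is Einstein.

The manifolds $X_v$ are defined for all $v\in(\RR^2)^k$ and form a smooth bundle with compact fibers, which is therefore trivial. In a trivialization, $\tg$ depends smoothly on $v$ and the norms depend continuously on $v$. By the implicit function theorem and uniqueness, $v\mapsto h_v\in\rho^sC^{2,1/2}$ is smooth. The regularity of the compactification is proven in Proposition \ref{prop:bdry}.

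If $k=0$, then $\|\cdot\|_*=\|\cdot\|_{2,w}$, and the operator $L$ of $g_v$ is within $\mathcal O(\eps)$ of that of $\tg$ in the weighted operator norm. It is thus injective on $\rho^sC^{2,1/2}$, and $g_v$ is nondegenerate by $(\ast)$.
\end{proof}

\section{Degenerations on $\RR^4$ and on other topologies}\label{sec:deg}

\begin{proof}[Proof of Theorem \ref{thm:handles}]
Attach the handles one at a time, applying Proposition \ref{prop:solve} with $k=0$. After each step, \cite{CDLS} provides the smooth compactification needed for the next one.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:ball} and \ref{thm:all}]
Hyperbolic space is nondegenerate by Lemma \ref{lem:vanish}. By Theorem \ref{thm:handles}, every manifold built from handles of index at most $2$ carries a nondegenerate metric. So let $Y=X$ carry such a metric, which we take to be hyperbolic when $X=B^4$.

In each $N_{v_i}$, attach a $2$-handle along $\mathcal K$, and a $1$-handle joining a point of $\{x=0,\ y=-\frac32\}$ to a point of $\partial Y$. By Lemma \ref{lem:ball}, $X_v$ is the boundary connected sum of $X$ with $k$ balls, so $X_v\cong X$. Fix $\eps$ small and $A$ large. Proposition \ref{prop:solve} and a trivialization of the bundle $(X_v)$ give a smooth family $(g_v)_{v\in\Omega}$ on $X$.

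\smallskip\noindent\textit{The conformal infinity.} It is that of $\tg$, and the conformal manifold $\partial X_v$ depends only on $v$ modulo $\Lambda^k$. In particular, the conformal manifolds $\partial X_{t\lambda}$ form a bundle over $\RR/\ZZ$. This bundle is a product away from the tori $\{x=0,\ y=2\}$, which lie in the $k$ summands $\mathbb S^3$ of the boundary. So its monodromy is supported in the interior of $k$ disjoint $3$-balls.

By Cerf's theorem \cite{Cer}, a compactly supported diffeomorphism of the open $3$-ball is isotopic to the identity with compact support. The bundle is therefore trivial, and $\partial_t$ has a lift to it whose flow is $1$-periodic. Extend this lift to a lift of $\partial_t$ on the bundle $(X_{t\lambda})_{t\geqslant t_0}$. Its flow identifies all the fibers with $X_{t_0\lambda}\cong X$, and in this identification the conformal infinity is $1$-periodic. This proves statement 1.

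\smallskip\noindent\textit{The limits.} Let $\min_i|v_i^j|\to\infty$. Along a subsequence, $v^j$ converges modulo $\Lambda^k$. The metrics $\tg$ then converge smoothly to a complete metric $\tg_\infty$ on the manifold obtained by attaching the same handles and leaving the cusps unfilled. This manifold is diffeomorphic to $X$ minus the $k$ cores.

By \eqref{eq:small}, we can write $h_{v^j}=\hat U_j+h'_j$ with $|U_j|$ and $\|h'_j\|_{2,w}$ uniformly small. By interior elliptic regularity, a subsequence of $g_{v^j}$ converges smoothly on compact sets to an Einstein metric $g_\infty$. It is uniformly close to $\tg_\infty$, hence complete. In the $i$-th cusp,
$$g_\infty=x^{-2}(dx^2+e+U_i)+\mathcal O(x^{-1/2}),$$
which is the stated form for $r=\log x$. By Proposition \ref{prop:bdry}, the compactified metrics are bounded in $C^{2,1/2}$ near the conformal boundary. They converge there in $C^2$, and the limit is of class $C^{2,1/2}$ with smooth conformal infinity. This proves statement 2.

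\smallskip\noindent\textit{Curvature and renormalized volume.} The curvature is uniformly bounded by Lemma \ref{lem:approx} and \eqref{eq:small}. If $Y$ is hyperbolic, then at each point the curvature of $g_v$ is within $\mathcal O(\eps+A^{-3})$ of that of an Einstein model $G_\kappa$ with $-1\leqslant\kappa\leqslant C\eps$. By Section \ref{sec:bh}, the sectional curvatures lie in $[-\frac32-\eta,\eta]$ for $\eps$ small and $A$ large.

By \cite{And01}, the renormalized volume is a fixed linear combination of the Euler characteristic of $X$ and of $\int|W|^2$, where $W$ is the Weyl tensor. This integral is conformally invariant, so the contribution of a fixed collar is bounded by Proposition \ref{prop:bdry}. The rest of the manifold has bounded curvature and bounded volume, since the volume form of $\tg$ in the cusps is $x^{-4}dx\,dy\,dz$. This proves statement 3.

\smallskip\noindent\textit{Proof of Corollary \ref{cor:proper}, on $B^4$ and on $X$.} Consider the curve of statement 1 at the times $t_0+n$, $n\in\mathbb N$. These metrics have the same conformal infinity and lie in one path component. The infimum of the volumes of unit balls is an isometry invariant. It is positive, and locally bounded below on $\mathcal E(X)$. Along our sequence it tends to $0$, because a unit ball at height $x$ in a cusp has volume $\mathcal O(x^{-3})$. So infinitely many of these metrics are pairwise non-isometric, and no subsequence converges in $\mathcal E(X)$.
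\end{proof}

\appendix

\section{Linear estimates on the model spaces}

\subsection{A maximum principle}

The following argument is that of Graham and Lee \cite{GL}. Note that $s(3-s)=\frac{35}{16}$ and $\frac32(3-\frac32)=\frac94$ are both larger than $\frac{17}8$.

\begin{lem}\label{lem:max}
Suppose that on an open set the curvature tensor is within a small universal constant of that of $\HH^4$, and that $\psi>0$ satisfies $\nabla^*\nabla\psi\geqslant\frac{17}8\psi$. At a positive local maximum of $|h|/\psi$, we have $|h|\leqslant16|Lh|$.
\end{lem}

\begin{proof}
On $\HH^4$ we have $Lh=\nabla^*\nabla h-2h+2(\tr h)g$. Under our assumption, Kato's inequality therefore gives
$$\langle Lh,h\rangle\geqslant|h|\,\nabla^*\nabla|h|-\tfrac{33}{16}|h|^2 .$$
At the maximum, $\nabla^*\nabla|h|\geqslant(|h|/\psi)\nabla^*\nabla\psi\geqslant\frac{17}8|h|$.
\end{proof}

\subsection{At an attaching sphere}

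\begin{lem}\label{lem:remove}
If $Lh=0$ on the base and $|h|\leqslant C(x/R)^s$ near an attaching sphere, then $|h|\leqslant C'x^s$ near it.
\end{lem}

\begin{proof}
Let $n\in\{2,3\}$ be the dimension of the variable $\xi$. For the metric $x^{-2}(dx^2+b^\flat)$,
$$\nabla^*\nabla(x^\alpha R^\beta)=\Big(\alpha(3-\alpha)-\beta(2\alpha+\beta+n-3)\frac{x^2}{R^2}\Big)x^\alpha R^\beta .$$
The coefficient equals $\frac{35}{16}$ for $x^s$, and it is at least $\frac94$ for $x^{3/2}R^{-s}$. The metric of the base changes it by $\mathcal O(R)$. So for $R_1$ small, Lemma \ref{lem:max} applies on $\{R\leqslant R_1\}$ with $\psi=C'x^s+\delta x^{3/2}R^{-s}$.

Choose $C'$ so that $|h|\leqslant C'x^s$ on $\{R=R_1\}$. We have $|h|/\psi\leqslant C\delta^{-1}x^{1/4}$, which tends to $0$ with $x$, and there is no positive interior maximum. Hence $|h|\leqslant\psi$, and we let $\delta\to0$.
\end{proof}

\subsection{On hyperbolic manifolds and black holes}

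\begin{lem}\label{lem:vanish}
A solution of $Lh=0$ vanishes in each of the following cases.
\begin{enumerate}
\item The manifold is complete and hyperbolic, and $h\in L^2$.
\item The metric is $G_\kappa$ with $\kappa\in[-1,0]$, the surface $\Sigma$ is complete and simply connected of curvature $\kappa$, and $|h|\leqslant Cr^{-s}$.
\item The manifold is $\HH^4$ and $|h|\leqslant C(\cosh d)^{-s}$, where $d$ is the distance to a geodesic.
\end{enumerate}
\end{lem}

\begin{proof}
We use Koiso's inequality \cite{Koi}. If $\Ric=-3g$ and $h'$ has compact support, integration by parts gives
$$\int|\nabla h'|^2\geqslant\int\nabla_lh'_{ij}\nabla_ih'_{lj}=\int|\delta h'|^2+3|h'|^2+\langle\Ro h',h'\rangle .$$
Hence $\int\langle Lh',h'\rangle\geqslant\int(3-\nu)|h'|^2$, where $\nu$ is the largest eigenvalue of $\Ro$. If $Lh=0$ and $\varphi$ is Lipschitz with compact support, then $\int\langle L(\varphi h),\varphi h\rangle=\int|d\varphi|^2|h|^2$. Therefore
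\begin{equation}\label{eq:koiso}
\int(3-\nu)\varphi^2|h|^2\leqslant\int|d\varphi|^2|h|^2 .
\end{equation}
In case 1 we have $\nu=1$, and we let $\varphi\to1$.

In case 2, the curvatures listed in Section \ref{sec:bh} give the eigenvalues of $\Ro$. They are $-3$ on $g$, $1+4\mu$ on the difference of the two blocks of $g$, $1-2\mu$ on trace-free tensors of either block, and $1+\mu$ on mixed tensors. Thus
$$3-\nu=2-4\mu=2(V+|\kappa|)/r^2 .$$
The volume form is $r^2dr\,d\theta\,dA_\gamma$ and $s>3/2$, so the integral of $|h|^2$ over $D\times\{p\}$ is bounded uniformly in $p$. We can thus remove a cutoff in $r$ and use functions $\varphi$ on $\Sigma$ in \eqref{eq:koiso}. This gives
$$\int2(V+|\kappa|)\,r^{-2}\varphi^2|h|^2\leqslant\int r^{-2}|d\varphi|_\gamma^2|h|^2 .$$

If $\kappa=0$, take logarithmic cutoffs $\varphi\to1$ on $\RR^2$, for which $\int|d\varphi|^2_\gamma dA_\gamma\to0$. We get $\int Vr^{-2}|h|^2=0$. If $\kappa<0$, take $\varphi=\exp(-\sqrt{|\kappa|}\,d_\gamma(p_0,\cdot))$. This function is in $L^2(\Sigma)$, so it can be approximated by compactly supported ones, and $|d\varphi|^2_\gamma=|\kappa|\varphi^2$. We get $\int(2V+|\kappa|)r^{-2}\varphi^2|h|^2\leqslant0$. In both situations $h=0$.

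In case 3, choose a totally geodesic plane containing the geodesic. Then $\HH^4$ is $G_{-1}$ over this plane, with $r\leqslant\cosh d$, and case 2 applies.
\end{proof}

\subsection{On a long cusp}

\begin{lem}\label{lem:ode}
Let $h$ be a translation-invariant tensor on the neck $\{x_1\leqslant x\leqslant x_v/x_1\}$, with the metric $g_c$. Suppose that $|L_ch|\leqslant\delta w$ on the neck, and that $|h|+|\nabla h|\leqslant\delta w$ at both ends. Then $|h-x^{-2}U|\leqslant C\delta w$ for some constant trace-free $U$, with $C$ universal.
\end{lem}

\begin{proof}
Let $\tau=\log x\in[\tau_1,\tau_2]$. On components in the orthonormal frame $(x\partial_x,x\partial_y,x\partial_z)$, the operator $L_c$ acts as
\begin{equation}\label{eq:ind}
-\partial_\tau^2+3\partial_\tau+c .
\end{equation}
Here $c=6$ on the span of $g_c$ and $dx^2/x^2$, $c=4$ on mixed components, and $c=0$ on trace-free tensors tangent to the torus; see \cite{GL}.

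If $c\geqslant4$, the operator \eqref{eq:ind} multiplies $e^{-\tau/2}$ by $c-\frac74$ and $e^{s\tau}$ by $c+\frac{35}{16}$. Both factors exceed $1$, so the maximum principle bounds these components by $C\delta w$.

If $c=0$, let $\varphi$ be a component and $f=-\varphi''+3\varphi'$. Then
$$\varphi'(\tau)=e^{3(\tau-\tau_2)}\varphi'(\tau_2)+\int_\tau^{\tau_2}e^{3(\tau-\tau')}f(\tau')\,d\tau' .$$
For $\tau'\geqslant\tau$ we have $w(\tau')\leqslant e^{s(\tau'-\tau)}w(\tau)$, and $s<3$. Hence $|\varphi'|\leqslant C\delta w$. Let $\tau_*$ be the point where the two terms of $w$ are equal, or the endpoint closest to it. Then $|\int_{\tau_*}^\tau w|\leqslant4w(\tau)$, so $|\varphi-\varphi(\tau_*)|\leqslant C\delta w$. The values $\varphi(\tau_*)$ define $U$.
\end{proof}

\section{Regularity at the conformal boundary}

In this appendix $\eps$ is fixed, and constants may depend on it.

\begin{prop}\label{prop:bdry}
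The tensor $\rho^2h_v$ is of class $C^{2,1/2}$ on $X_v$, vanishes on $\partial X_v$, and depends smoothly on $v$ in this topology. Its $C^{2,1/2}$ norm on a fixed collar of the boundary is bounded independently of $v$.
\end{prop}

\begin{proof}
The metric $\rho^2\tg$ is smooth on $X_v$, and $|\Phi(0)|_{\tg}=\mathcal O(\rho^2)$. So the tensor $\Phi(0)$ is smooth up to the boundary. On tensors which are smooth up to the boundary, $L$ acts to leading order as \eqref{eq:ind} acts on $e^{2\tau}$, that is, by multiplication by $2+c\neq0$. Hence there is a tensor $h_2$, smooth on $X_v$ and supported in a collar, with
$$\Phi(0)+Lh_2\in\rho^3C^{0,1/2}.$$
It can be chosen to depend smoothly on $v$, and only on $v$ modulo $\Lambda^k$.

The quadratic remainder $Q(h)=\Phi(h)-\Phi(0)-Lh$ maps a neighborhood of $0$ in $\rho^sC^{2,1/2}$ smoothly into $\rho^{2s}C^{0,1/2}$. Therefore
$$L(h_v-h_2)=-\Phi(0)-Lh_2-Q(h_v)\in\rho^{5/2}C^{0,1/2}.$$
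By $(\ast)$ and Proposition \ref{prop:linear}, $L$ is invertible for both weights $s$ and $5/2$. So $h_v-h_2$ lies in $\rho^{5/2}C^{2,1/2}$ and depends smoothly on $v$ in this space. For a tensor $h$ in this space, the coordinate components of $\rho^2h$ have $j$-th derivatives $\mathcal O(\rho^{5/2-j})$ for $j\leqslant2$, and their second derivatives are $\frac12$-Hölder up to the boundary; see \cite[Lemma 3.7]{Lee}. This proves the first assertion.

For the uniform bound, let $\chi_0$ be a cutoff equal to $1$ on the collar and supported outside the cusps. Choose $v'\equiv v$ modulo $\Lambda^k$ in a fixed compact subset of $\Omega$. We can view $\chi_0(h_v-h_2)$ as a tensor on $X_{v'}$. By \eqref{eq:small}, its image under $L$ is bounded in $\rho^{5/2}C^{0,1/2}$ independently of $v$. The inverses of $L$ on these spaces are bounded as $v'$ ranges over the compact set, which gives the bound.
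\end{proof}

\end{document}
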